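# Deterministic Dynamic Dictionaries in poly(log log n) Time for Every Word Length

Claude

*Autonomous unpublished manuscript*

## Abstract

We study deterministic dynamic dictionaries in the Word-RAM model. A dictionary stores a set of $n$ keys of $w$ bits and supports lookups, insertions and deletions. We allow $O(n)$ words of space and the standard instruction set, including multiplication.

For general $w$, the best known bound on all three operations is $O(\sqrt{\log n/\log\log n})$, due to Andersson and Thorup [STOC 2000]. It is obtained by predecessor search, for which it is optimal.

We improve this bound exponentially. For every word length, there is a deterministic dictionary in linear space taking
$$O\big((\log\log n)^2/\log\log\log n\big)$$
time per operation, worst-case for lookups and amortized for updates. At the cost of one more factor of $\log\log n$, all operations are worst-case. The displayed bound equals the best one known for keys of $O(\log n)$ bits. Both results are reductions from keys of any length up to $w$ to predecessor search on keys of $\operatorname{polylog}(n)$ bits. They build on the block-parallel key compression that Domingues [2026] introduced to save space in fusion nodes, which we use to rebuild hash functions in less than constant time per key.

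## 1 Introduction

This paper concerns the time needed to maintain a set of $w$-bit keys without randomness. A *dynamic dictionary* stores a set $S$ of $n$ keys, each with a one-word value, and supports:

1. $\mathtt{lookup}(x)$, which decides whether $x\in S$ and, if so, returns its value, and
2. $\mathtt{insert}(x)$ and $\mathtt{delete}(x)$, which we call *updates*.

With randomization, all operations take $O(1)$ expected amortized time in $O(n)$ words [DKM+94]. A static set also admits constant-time lookups in linear space [FKS84], with a deterministic construction in $O(n\log n)$ time [HMP01]. The deterministic dynamic case is an old question [Sun91, Mil98], and is the first problem in Thorup's list in memory of Pătraşcu [Tho13]. Recently, Yingchareonthawornchai and Zuzic [YZ26] ruled out constant time: for $w=2\lceil\log_2 n\rceil$, the amortized time is $\Omega(\log\log\log n)$.

The upper bounds depend strongly on $w$. Exponential search trees [AT07] take $O((\log\log n)^2/\log\log\log n)$ time when $w=\operatorname{polylog}(n)$, and dynamic fusion trees [PT14] take $O(1)$ time when $w=n^{\Omega(1)}$. The best bound that holds for all $w$ has remained the $O(\sqrt{\log n/\log\log n})$ of [AT07]; see [YZ26, §1.4]. These structures answer predecessor queries, and for that problem the bound is tight [BF02]. Any improvement must therefore give up the order of the keys.

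Deterministic hashing does so, but its updates have been slow. The closest result to ours is by Pagh [Pag00], who obtains $(\log\log n)^{O(1)}$ time for lookups and $(\log n)^{O(1)}$ time for updates. The difficulty is that new keys can be chosen to collide under the current hash functions, so the stored keys have to be rehashed many times.

We show that $(\log\log n)^{O(1)}$ time suffices for all operations and all word lengths. Table 1 compares the results.

| Reference | Word length | Lookup | Update |
|---|---|---|---|
| [HMP01] | any | $O(1)$ | $O(n^{\epsilon})$ |
| [Pag00] | any | $(\log\log n)^{O(1)}$ | $(\log n)^{O(1)}$ |
| [PT14] | any | $O(\log_w n)$ | same |
| [AT07] | any | $O(\sqrt{\log n/\log\log n})$ | same |
| [AT07] | $\operatorname{polylog}(n)$ | $O((\log\log n)^2/\log\log\log n)$ | same |
| **Theorem 1** | any | $O((\log\log n)^2/\log\log\log n)$ | same, amortized |
| **Theorem 2** | any | $O((\log\log n)^3/\log\log\log n)$ | same, worst-case |

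*Table 1: Deterministic dynamic dictionaries in $O(n)$ words.*

### 1.1 Contributions

Here we state the results and outline their proofs. Every data structure below is deterministic, and time bounds are worst-case unless called amortized. We express them in terms of the following quantity.

**Definition 1.** Let $T(n)$ bound the time of insertion, deletion, predecessor and successor in a linear-space structure for $O(n)$ keys of $\min\{w,O(\log^{100}n)\}$ bits. We assume $T(n)=O(\log n)$ and $T(\Theta(n))=\Theta(T(n))$.

For keys smaller than $U\le 2^w$, exponential search trees take $O(\log\log n\cdot\log\log U/\log\log\log U)$ time in linear space [AT07]. Hence we may take
$$T(n)=O\big((\log\log n)^2/\log\log\log n\big).$$

**Theorem 1 (Amortized updates).** For every word length, there is a dynamic dictionary using $O(n)$ words that takes $O(T(n))$ time for lookups and $O(T(n)+\log\log n)$ amortized time for updates.

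**Theorem 2 (Worst-case updates).** For every word length, there is a dynamic dictionary using $O(n)$ words that takes $O(T(n)\log\log n)$ time for lookups and updates.

After a standard simplification, the proofs have two parts: (1) a dictionary for keys that are shorter than a word by a polylogarithmic factor, and (2) a reduction from full-length keys to such short keys.

#### 1.1.1 Wide words

For a capacity $N$, let $L$ be the smallest power of two with $L\ge 2+\log_2N$, and let $q=L^7$. We call $w$ *wide* if
$$L^{100}\le w\le N^{1/3}.$$
An *incremental dictionary* supports lookups and insertions of new keys, uses $O(N)$ words, and may take $O(N)$ time to initialize. We write $T$ for $T(N)$.

**Lemma 1.** To prove Theorems 1 and 2, it suffices to achieve their time bounds, with $N$ in place of $n$, for incremental dictionaries of at most $N$ keys when $w$ is wide.

#### 1.1.2 Short keys

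The central idea of Domingues [Dom26] is that one compression, described by a few ancillary values, can be applied to all blocks of a word in $O(1)$ time. There the blocks are parts of one key, and the gain is in space. We first let the blocks be $q$ *different* keys. Then a perfect hash function for $m$ keys can be found in time $m/\operatorname{polylog}(N)$, so repeated rehashing becomes cheap.

This yields $O(\log N)$ static tables, and a lookup must find the right one. We cannot update a per-key directory whenever tables are merged. Instead, we record the hash values that a key had in *older* tables, and show that this record remains useful after merges.

**Lemma 2.** Let $w$ be wide and $K\in\{1,q\}$. There is an incremental dictionary for at most $\min\{N,NK/L\}$ keys of $O(w/K)$ bits, taking $O(T)$ time for lookups and $O(T+q/K)$ time for insertions.

#### 1.1.3 Long keys

We cut a full-length key into $q$ fields and keep a trie in which each key creates at most one edge. An edge is a short key, so Lemma 2 stores the edges. The trie has few internal nodes, and a binary search over the depth finds where a key leaves them.

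To avoid this binary search, we use the parallel compression again, now on the fields of one key. We also postpone an insertion until a single predecessor search can place the key.

**Lemma 3.** Let $w$ be wide. There are incremental dictionaries for at most $N$ keys of $w$ bits with either of the following bounds:

1. $O(T\log L)$ time for lookups and insertions;
2. $O(T)$ time for lookups and $O(T+\log L)$ amortized time for insertions.

*Proof of Theorems 1 and 2.* Since $\log L=O(\log\log N)$, Lemma 1 with Lemma 3(2) gives Theorem 1, and with Lemma 3(1) gives Theorem 2. ∎

**Earlier ideas.** Hashing by selecting bits of an error-correcting code is due to Miltersen [Mil98] and Hagerup, Miltersen and Pagh [HMP01]. Pagh [Pag00] combined it with the logarithmic method [BS80] and predecessor search on the resulting signatures; Lemma 2 with $K=1$ is essentially his trade-off. Hashing all fields of a key at once goes back to the randomized signature sort [AHNR98]. Ružić [Ruž09] used wide words to construct deterministic signatures for a static set quickly. The binary search on prefix lengths is from [Wil83].

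### 1.2 Organization

Section 2 collects the tools and proves Lemma 1. Section 3 constructs hash functions for packed keys and shows how to search many tables at once. Section 4 proves Lemma 2, and Section 5 proves Lemma 3. Section 6 lists open problems.

## 2 Preliminaries

**Notation.** We write $[m]=\{0,\dots,m-1\}$ and $\lg m=\lceil\log_2m\rceil$. The first $i$ symbols of a sequence $\rho$ are $\rho[1:i]$. Outside Section 2.3, $w$ is wide. In particular $N$ is large, and an address in a structure of $O(N)$ words has $O(L)$ bits.

### 2.1 Computational model

We use the Word-RAM in which an address fits in a word, and addition, multiplication, shifts and bitwise operations take constant time. Space is measured by the highest address in use. As in [PT14, Dom26], the constants used by fusion nodes, which depend only on $w$, are available.

A value of $O(w)$ bits is treated as one word, at a constant slowdown. All further masks and constants are computed during initialization, which is possible because $N\ge w^3$.

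#### 2.1.1 Packed arrays

A word may be viewed as an array of equal blocks. Blockwise addition and comparison, conditional writes, copying a value to all blocks, and searching for a block with a given value take $O(1)$ time [FW93, PT14]. So does finding the most significant set bit, and hence the longest common prefix of two words.

Let $m\ge K$ be powers of two. Then $m$ integers packed $K$ to a word, with a spare bit each, can be sorted in $O((m/K)\log^2m)$ time [AH97]. Indeed, the bitonic network [Bat68] has $O(\log^2m)$ layers. A layer compares every index $i$ with $i\oplus2^j$, for a fixed $j$, in a direction given by one bit of $i$. This takes $O(1)$ packed operations per word.

#### 2.1.2 Compression and small sets

Following [Dom26], a function is *simple* if it consists of $O(1)$ additions, bitwise operations, shifts by constants and multiplications by constants. For an array $P$ of bit positions, possibly with repetitions, the *compression* $\Pi_P(x)=\sum_i x[P[i]]\,2^i$ lists the bits of $x$ at those positions.

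**Lemma 4** ([Dom26, Theorem 6, Observation 2 and Lemma 8], extending [PT14]). Let $b\le w$.

1. If $P$ has $k\le\min\{b^{1/3},w^{1/4}\}$ entries from $[b]$, then $\Pi_P$ is a simple function on $b$-bit values. Its constants occupy $O(b)$ bits and are updated in $O(1)$ time when an entry is inserted into $P$.
2. A simple function on $b$-bit values can be applied to all $b$-bit blocks of a word in $O(1)$ time, with the same constants.

We also use the separation of a fusion node into a rank index and its keys [Dom26, Theorems 5 and 6; PT14]. For at most $w^{1/4}$ keys, the index has $O(w)$ bits. It supports rank queries and insertions in $O(1)$ time, given $O(1)$-time access to the key of each rank.

We provide this access by a packed array of addresses, sorted by key, with the keys stored elsewhere. The array has $O(Lw^{1/4})=O(w)$ bits. We call the index together with this array a *small set*.

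**Observation 1.** A small set of at most $L^{25}$ keys occupies $O(1)$ words. Membership, predecessor, successor, insertion, and *copying the whole set* take $O(1)$ time.

### 2.2 An error-correcting code

The following is a variant of the outer code of Belazzougui [Bel14]. We include the proof because we need the code to be a simple function.

**Lemma 5.** For $4\le b=O(w)$, there is a simple function $E$ from $b$ bits to $b'=O(b)$ bits such that $E(x)$ and $E(y)$ differ in at least $b'/(32L)$ positions whenever $x\ne y$. Its constants are computable in $O(w^2)$ time.

*Proof.* Let $\ell=\lg b\le L$ and $k=\lceil b/(4\ell)\rceil$, and let $p$ be a prime between $2^{\ell+1}$ and $2^{\ell+2}$. Let $G(X)$ be $(X-1)^k$ with its coefficients reduced to $[p]$.

For $r\in[4]$, the integer $(x\gg r\ell)\wedge(0^{3\ell}1^\ell)^k$ equals $F_r(2^{4\ell})$ for a polynomial $F_r$ of degree less than $k$ with coefficients in $[2^\ell]$. Every coefficient of $F_rG$ is less than $k2^\ell p\le2^{4\ell}$. Thus one multiplication by $G(2^{4\ell})$ lists these coefficients in $2k$ blocks of $4\ell$ bits. Let $E(x)$ be the concatenation of the four products, so $b'=32k\ell$.

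If $x\ne y$, their polynomials differ modulo $p$ for some $r$. Over $\mathbb F_p$, the difference of the two products is then a nonzero multiple of $(X-1)^k$ of degree less than $2k<p$. Write it as $\sum_i a_iX^{e_i}$ with all $a_i\neq0$. Applying $(X\,d/dX)^j$ and setting $X=1$ gives $\sum_i a_ie_i^j=0$ for all $j\in[k]$. The $e_i$ are distinct modulo $p$, so by the Vandermonde determinant there are more than $k$ terms. Hence the codewords differ in more than $k=b'/(32\ell)$ blocks. ∎

### 2.3 Global rebuilding

*Proof of Lemma 1.* If $w<L^{100}$, the structure of Definition 1 is itself a dictionary with time $O(T)$. If $w>N^{1/3}$, the linear-space fusion tree of [PT14] takes $O(1+\log_wN)=O(1)$ time. So we have an incremental dictionary for every $N$ and $w$.

Give each key a cell with its value and a bit saying whether it is present, and link the present keys in a list. Deletion and reinsertion change only this cell and the list.

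We now rebuild globally [Ove83]. A phase that begins with $n$ keys lasts $n/4$ updates. In its first half, we initialize a new dictionary whose capacity is a power of two $N\in[2n,4n)$. In its second half, we copy $O(1)$ present keys per update and apply each update to both dictionaries. The new dictionary then replaces the old one. During its two phases it receives at most $n+n/4+5n/16<N$ distinct keys, and the size of the set stays $\Theta(N)$. Sets of constant size are kept in a list.

Reserve two memory regions of $O(N)$ words for each power of two $N$, in increasing order of $N$. The highest address in use is then $O(n)$. ∎

In the incremental dictionaries below, memory is allocated consecutively. Apart from scratch space and the internal memory of $O(1)$ predecessor structures, it is never reused.

## 3 Tables and stacks

This section develops the two tools common to short and long keys. The first finds a hash function for a static set. The second searches many static sets together.

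### 3.1 Compressing many keys at once

Let $K\in\{1,q\}$, and consider keys of $O(w/K)$ bits. Set $s=256L^3$. The *record* of a key $x$ holds, from the most significant end, a spare bit, an $s$-bit signature, $E(x)$, and the address of $x$. Its length is a power of two $f=\Theta(w/K)$. A *row* is a word of $K$ records.

**Lemma 6.** Suppose $m$ distinct keys are given as $m/K$ rows, where $m$ is a power of two and $K\le m\le N$. In $O(mL^5/K)$ time and $O(m/K)$ words, we can find an array $P$ of $s$ positions such that $\sigma(x)=\Pi_P(E(x))$ is injective on the keys, and sort the records by $\sigma$.

*Proof.* Start with an empty $P$ and repeat the following round.

1. Apply $\Pi_P$ to all records of each row by Lemma 4, write the results in the signature fields, and sort the records.
2. For each pair of adjacent records with equal signatures, form the XOR of their codewords. If there is no such pair, stop.
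3. Append to $P$ a position that is set in the largest number of these XORs.

Step 1 takes $O(L^2m/K)$ time. Step 2 takes $O(1)$ time per row, using a shift by one record and a conditional write that zeroes the other pairs.

For Step 3, treat each residue $r\in[L]$ separately; note that $L$ divides $f$. Shift each row of XORs right by $r$, keep every $L$-th bit, and add up the rows. Then add up the $K$ records of the sum by $\lg K$ shifts and additions. This gives the counts of all positions congruent to $r$, as $L$-bit blocks. They do not overflow, since $m<2^{L-1}$. A binary search on the value, with packed comparisons, finds a largest count in $O(L)$ time. In total, a round takes $O(L^2m/K)$ time.

To bound the number of rounds, group the keys into classes of equal signature, and let
$$\Phi=\sum_x\log_2|\text{class of }x|.$$
Suppose Step 2 finds $a>0$ pairs. At most $2a$ keys lie in classes of size at least two, so $\Phi\le2aL$. By Lemma 5 and averaging, the chosen position separates at least $a/(32L)$ of the pairs.

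Consider a class in which $c$ pairs are separated. Each such pair has one key in the smaller part of the class, and each key is in at most two pairs. So the smaller part has at least $c/2$ keys, and the term of each of them drops by at least $1$. Therefore $\Phi$ drops by at least $a/(64L)\ge\Phi/(128L^2)$.

Initially $\Phi\le2^{2L}$, and $\Phi\ge2$ as long as two keys collide. Hence at most $256L^3=s$ positions are chosen. Finally, pad $P$ to length $s$ with position $0$ and perform Step 1 once more. ∎

### 3.2 Routing

**Definition 2.** A *table* $C$ has a unique nonzero $O(L)$-bit identifier $\mathrm{id}(C)$, which is its address, and a signature function $\sigma_C$. It assigns to each signature at most one key, its *candidate*, whose address can be found in $O(T)$ time. A table never changes once built.

A *stack* is a sequence $A=(C_1,\dots,C_h)$ of at most $2L$ tables. The *path* of a key $x$ in $A$ is the sequence of symbols
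$$\pi_A(x)=\big((\mathrm{id}(C_1),\sigma_{C_1}(x)),\ \dots,\ (\mathrm{id}(C_h),\sigma_{C_h}(x))\big).$$

A symbol determines its candidate, regardless of the stack in which it appears.

In each of our two uses, all signature functions are compressions of one $O(w)$-bit encoding of $x$, computable in $O(1)$ time. Paths have $O(L^4)$ bits in Section 4 and $O(L^{11})$ bits in Section 5. We give all symbols the same power-of-two length, and represent a path as an integer with its first symbol most significant, padded by zeros.

By Lemma 4, $\pi_A(x)$ is computed in $O(1)$ time. One compression, for the concatenated position arrays, places all signatures, and a mask and an OR write the identifiers. We call the constants for this computation the *descriptor* of $A$. It is built in time linear in the bit length of a path.

A *router* stores a set of paths, initially only the empty one. A path is *known* if it is a prefix of a stored path. For a path $\rho$, let $j$ be the length of its longest known prefix. The router has two operations:

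- $\mathtt{add}(\rho)$: if $\rho$ is not known, *mark* the prefix $\rho[1:j+1]$ and store $\rho$.
- $\mathtt{probe}(\rho)$: return $j$, and a small set consisting of the candidates of those symbols $\rho[i]$ for which $\rho[1:i]$ is marked or $i=j+1$.

**Lemma 7.** For $O(N)$ stored paths, both operations take $O(T)$ time, and each stored path uses $O(1)$ words.

*Proof.* For a known path $\alpha$, let $Q_\alpha$ be the set of candidates of the symbols $\alpha[i]$ with $\alpha[1:i]$ marked. It has at most $2L$ keys. A prefix can be marked only when it becomes known, so $Q_\alpha$ never changes.

Keep the stored paths in a predecessor structure. With each, keep a packed array that gives, for every prefix $\alpha$, the address of a small set representing $Q_\alpha$.

To probe $\rho$, find its predecessor and successor, allowing equality. One of them has the longest common prefix with $\rho$. This gives $j$ and $Q_{\rho[1:j]}$. Copy that set, and insert the candidate of $\rho[j+1]$ if there is one. The result $Q$ is the answer.

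To add an unknown $\rho$, probe it, keep $Q$, and insert $\rho$ into the predecessor structure. Entries $0,\dots,j$ of its array are copied from the neighbor just found, and all later entries point to $Q$. This takes $O(1)$ packed operations. ∎

## 4 Short keys

We prove Lemma 2 in two steps. We first give a condition under which one probe searches a whole stack, and then maintain that condition in worst-case time.

### 4.1 Searching a stack

For a set of $m$ keys, apply Lemma 6 and keep the sorted rows. The candidate of a signature is the key of the set with that signature, if any.

To find candidates, insert the pair (identifier, first signature) of each row into a predecessor structure shared by all tables. One predecessor search finds the row, and a packed search finds the record. Since $T=O(L)$, this table is built in $O(mL^5/K)$ time and occupies $O(m/K)$ words.

Call a stack $A=(C_1,\dots,C_h)$ *ready* if, for every $i$ and every key $x$ of $C_i$, the path $\pi_A(x)[1:i-1]$ is known. The condition on $x$ does not involve its own table. This is why merging tables does not require a new path for each merged key.

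**Lemma 8.** Suppose that $\mathtt{add}$ is called only on paths in stacks that are ready at the time of the call. If $A$ is ready and $x$ is a key of one of its tables, then the set returned by $\mathtt{probe}(\pi_A(x))$ contains $x$.

*Proof.* Let $x$ be a key of $C_i$ and $\rho=\pi_A(x)$, so $x$ is the candidate of $\rho[i]$. Readiness gives $j\ge i-1$. If $j=i-1$, we are done.

Otherwise, consider the call that made $\rho[1:i]$ known. By the identifiers, its stack also began with $C_1,\dots,C_i$. That stack was ready and $x$ is a key of $C_i$, so $\rho[1:i-1]$ was already known. Thus the call marked $\rho[1:i]$. ∎

### 4.2 De-amortization

Divide the insertions into *batches* of $q$ keys, numbered from $0$. *Step* $t$ is the period in which batch $t$ arrives.

Consider a dyadic interval of batches $I=[e-2^k,e)$, where $2^k$ divides $e$, and let $\delta(I)=\lfloor2^k/L\rfloor$. We build a table for the keys of $I$ during steps $e,\dots,e+\delta(I)$. We say that $I$ is *due* from step $e+2\delta(I)$ on.

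Let $A_t$ be the stack of the inclusion-maximal intervals that are due at step $t$, from left to right. Single batches have $\delta=0$, so $A_t$ partitions $[0,t)$.

If $I$ belongs to $A_t$, its dyadic parent is not due. The parent is due by step $e+2^k+2^{k+2}/L\le e+2^{k+1}$, so $t-2^{k+1}<e\le t$. Hence $A_t$ has at most two intervals of each length, and at most $2L$ in total.

For a batch $y<t$, let $A_{t,y}$ be the part of $A_t$ before the interval that contains $y$. The *job* $(t,y)$ calls $\mathtt{add}(\pi_{A_{t,y}}(x))$ for every key $x$ of batch $y$. Running these jobs for all $y<t$ would make $A_t$ ready, but few of them are needed.

For $t\ge1$, set $g(t)=g$ if $t\equiv g\pmod{gL/2}$ for a power of two $g\ge2$, and set $g(t)=1$ otherwise. Such a $g$ is unique, since it is the largest power of two dividing $t$. We schedule only the jobs
$$(t,y)\quad\text{with}\quad t-g(t)\le y<t.$$
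Job $(t,y)$ is *released* at step $\lceil(t+y)/2\rceil$ and has *deadline* $t$. In each step we first do the construction work on tables. We then run seven released jobs, or all that remain if there are fewer, in lexicographic order of $(t,y)$.

**Lemma 9.** Every job runs by its deadline. When job $(t,y)$ runs, batch $y$ is complete and $A_{t,y}$ is built and ready. At the end of step $t$, the stack $A_t$ is built and ready.

*Proof.* **Deadlines.** Take a window of $\lambda$ consecutive steps. We count the jobs whose release and deadline both lie in it, according to $g(t)$.

- Deadlines with $g(t)=1$ contribute at most $\lambda$ jobs.
- For a power of two $2\le g\le\lambda$, at most $2\lambda/(gL)+1$ deadlines have $g(t)=g$, and they contribute at most $2\lambda/L+g$ jobs. There are at most $L$ such values of $g$, for a total of at most $4\lambda$.
- At most one deadline has $g(t)>\lambda$, because $g(t)$ divides $t$. Its jobs released in the window have $t-y<2\lambda$, so there are at most $2\lambda$ of them.

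The total is at most $7\lambda$. We conclude by the usual earliest-deadline argument [Hor74]. Suppose a job misses its deadline $b$. Let $a$ be the earliest step such that each of the steps $a,\dots,b$ runs seven jobs with deadline at most $b$. No released job with such a deadline was left over from step $a-1$. So these jobs and the missed one were all released in $[a,b]$, contradicting the count.

**The scheduled jobs suffice.** We claim that for all $y<t$, there is a scheduled job $(t',y)$ with $t'\le t$ such that $A_{t,y}$ is a prefix of $A_{t',y}$. If $y\ge t-g(t)$, take $t'=t$.

Otherwise, every interval $I$ of $A_{t,y}$ ends at some $e\le y<t-g(t)$. Suppose $I$ became due exactly at step $t=e+2\delta(I)$. Then $\delta(I)\ge1$ and $L\delta(I)$ divides $e$. This gives $g(t)=2\delta(I)$ and $e=t-g(t)$, a contradiction. So all intervals of $A_{t,y}$ were due, and maximal, at step $t-1$. Hence $A_{t,y}$ is a prefix of $A_{t-1,y}$, and the claim follows by induction on $t$.

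**Preconditions.** The release step of $(t,y)$ is at least $y+1$, so its batch is complete. An interval $I$ of $A_{t,y}$ has $e\le y$ and $e+2\delta(I)\le t$. Its table is therefore built by step $e+\delta(I)\le(t+y)/2$.

For every $y'<y$, the claim gives a job $(t',y')$ that is released no later than $(t,y)$ and precedes it lexicographically. That job has already run, so the paths of batch $y'$ in $A_{t,y'}$ are known. Thus $A_{t,y}$ is ready.

Finally, the tables of $A_t$ are built by step $t$, and the claim together with the deadlines shows that $A_t$ is ready at the end of that step. ∎

*Proof of Lemma 2.* An insertion stores its key and value, and appends the record of the key to a sequence of rows. Tables are built from copies of these rows. During step $t$, the keys of batches $t-1$ and $t$ are also kept in two small sets. A lookup searches these two sets and probes its path in $A_{t-1}$, which is empty for $t\le1$. By Lemmas 7, 8 and 9, it is correct and takes $O(T)$ time.

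We bound the work in one step. A table for $2^k$ batches costs $O(2^kqL^5/K)$, spread over at least $2^k/L$ steps. At most one table of each of the at most $L$ sizes is under construction. So construction takes $O(qL^7/K)=O(q^2/K)$ time per step.

A job takes $O(L^4+qT)$ time, including its descriptor, and the descriptor of $A_t$ takes $O(L^4)$ time. At step $\tau$, a pending job has its deadline $t$ in $[\tau,\tau+g(t))$, which leaves at most one deadline for each of the $O(L)$ values of $g$. With a counter for each, the next job is selected in $O(L)$ time.

We spread this work over the $q$ insertions of the step, never pausing inside a router or predecessor operation. Each insertion takes $O(T+q/K)$ time.

Each key lies in at most $L$ tables, using $O(L/K)$ words. There are at most seven calls to $\mathtt{add}$ per key on average, and $O(N)$ words suffice to index the tables by their intervals. The space is $O(N)$. ∎

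## 5 Long keys

We now reduce keys of $w$ bits to short keys. Both parts of Lemma 3 use the same trie, and differ in how they search its internal nodes.

### 5.1 A trie that never moves keys

We may assume that a key consists of $q$ *nonzero* fields of $\beta$ bits, where $\beta=\Theta(w/q)$ is a power of two. To arrange this, cut the key into $q$ pieces of $\beta/2$ bits. Mask the even and the odd pieces into two words, align and concatenate them, and set one bit in each gap.

A prefix of $d$ fields is represented by padding it with zero fields, and has *depth* $d$. We write $\operatorname{lcp}(x,y)$ for the number of leading fields common to $x$ and $y$.

The nodes of the trie are prefixes. Each is either *internal* or a *leaf*. The root is internal, the parent of any other node is internal, and internal nodes have depth less than $q$. Let $\operatorname{top}(x)$ be the deepest internal node that is a prefix of $x$.

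A non-root node is identified by the address of its parent and its last field. This is a key of $O(w/q)$ bits. We store these keys by Lemma 2 with $K=q$, so finding or creating a child takes $O(T)$ time.

Each key is *assigned* to a node once, and stays there. The *load* of a node is the number of keys assigned to it. We will keep all loads at most
$$M=L^{13}.$$
Node $v$ has a small set $W_v$ of the keys assigned to $v$ or to its ancestors. Its size is at most $qM=L^{20}$. There are two ways to change the trie.

- **Assigning $x$, given $u=\operatorname{top}(x)$.** Find the child $v$ of $u$ that is a prefix of $x$. If it is missing, create it as a leaf, with $W_v$ a copy of $W_u$. Insert $x$ into $W_v$.
- **Promoting a leaf** of depth less than $q$. Declare it internal. Its keys stay where they are.

Keys are assigned only to leaves, so the set of an internal node never changes, and the copies remain correct. An assignment takes $O(T)$ time and creates at most one node.

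For an internal node $u$ that is a prefix of $x$, define $\mathtt{search}(x,u)$ as follows. Look for $x$ in $W_v$, where $v$ is the child of $u$ that is a prefix of $x$, or in $W_u$ if there is no such child.

**Observation 2.** $\mathtt{search}(x,u)$ takes $O(T)$ time. It finds $x$ whenever $x$ is assigned to a node whose parent is no deeper than $u$. In particular, $\mathtt{search}(x,\operatorname{top}(x))$ finds every assigned key $x$.

Indeed, the node of $x$ is then $v$, $u$, or an ancestor of $u$.

### 5.2 Worst-case time

We promote one leaf at a time, always a fullest one. The bound on the loads is the argument of Dietz and Sleator [DS87] and Levcopoulos and Overmars [LO88].

*Proof of Lemma 3(1).* Store the non-root internal nodes, as full-length keys, by Lemma 2 with $K=1$. The internal nodes are closed under prefixes, so a binary search on the depth finds $\operatorname{top}(x)$ with $O(\log q)=O(\log L)$ lookups. A lookup then calls $\mathtt{search}$, and an insertion assigns its key.

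Divide the insertions into rounds of $q$. At the start of a round, choose a leaf of largest load among the leaves of depth less than $q$, if there is one. A predecessor structure on the pairs (load, address) finds it. During the round, insert this leaf into the dictionary of internal nodes, and at the end of the round promote it.

That insertion takes $O(q)$ time, which is $O(1)$ per key of the round. To allow lookups meanwhile, keep two copies of the dictionary, and update one in each half of the round while querying the other. A node that is found but not yet promoted is ignored. There are at most $\lceil N/q\rceil\le N/L$ rounds, so Lemma 2 applies and the space is $O(N)$.

It remains to bound the loads. A leaf of depth $q$ has load $1$. Among the other leaves, let $a_k(r)$ be the average of the $k$ largest loads after $r$ rounds, padding with zeros. Consider any $k$ leaves after round $r+1$. At the start of that round, none had a larger load than the leaf chosen for promotion, so their loads averaged at most $a_{k+1}(r)$. Together they gained at most $q$ keys. Thus
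$$a_k(r+1)\le a_{k+1}(r)+q/k.$$
Since $a_k(0)=0$, we get $a_1(r)\le q(1+1/2+\dots+1/r)\le qL$. Within a round a load grows by at most $q$, so every load is at most $q(L+1)\le M$. ∎

### 5.3 Removing the binary search

For Lemma 3(2), a leaf is promoted as soon as its load reaches $M$. Hence there are at most $1+N/M$ internal nodes. Each keeps an array of its ancestors, including itself, built in $O(q)$ time at its promotion.

We store the internal nodes in tables that apply one compression to all fields.

**Lemma 10.** For a nonempty set $X$ of $m$ internal nodes, we can build in $O(mL^{12})$ time a table $C$ with $qs$-bit signatures such that, for every key $x$, the candidate of $\sigma_C(x)$ is a node $z\in X$ maximizing $\operatorname{lcp}(x,z)$.

*Proof.* Sort the $mq$ fields of the nodes, including zero fields, and remove duplicates. Add unused values until their number is a power of two. By Lemma 6 with $K=1$, we find in $O(mqL^5)=O(mL^{12})$ time a signature function $\sigma$ that is injective on these values. For $x$ with fields $x_1,\dots,x_q$, define
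$$\sigma_C(x)=\sigma(x_1)\,\sigma(x_2)\cdots\sigma(x_q).$$

All the codewords $E(x_1),\dots,E(x_q)$ are computed in $O(1)$ time by Lemma 4(2), after splitting the fields into $O(1)$ interleaved groups to leave room for the output. Then $\sigma_C$ is a compression of this encoding, as Section 3.2 requires.

Insert $(\mathrm{id}(C),\sigma_C(z))$ for every $z\in X$ into a shared predecessor structure. The candidate of a signature is the node of $X$ whose signature has the longest common prefix with it. It is found among its predecessor and successor, with ties resolved in favor of the predecessor.

Let $z$ be the candidate for $x$, let $z'\in X$, and let $d=\operatorname{lcp}(x,z')$. The signatures of $x$ and $z'$ agree on the first $d$ fields, so those of $x$ and $z$ do too. As $\sigma$ is injective on the fields of $z$ and $z'$, these nodes have the same first $d$ fields. Hence $\operatorname{lcp}(x,z)\ge d$. ∎

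We partition the internal nodes into a stack $A=(C_1,\dots,C_h)$ of such tables, initially one table holding the root. We use a new router, in which we add only paths that extend a stored path by at most one symbol. Consequently, every known path is stored, and every nonempty known path is marked.

Define $\mathtt{guess}(x)$ as follows. Probe $\pi_A(x)$, obtaining $j$ and a small set. Since all known prefixes are marked, this set holds the candidates from all tables $C_i$ with $i\le j+1$. Among the neighbors of $x$ in it, take the node $z$ maximizing $\operatorname{lcp}(x,z)$. Return the ancestor of $z$ of depth $\operatorname{lcp}(x,z)$, which exists because the fields of $x$ are nonzero. Lemma 10 gives the following.

**Observation 3.** $\mathtt{guess}(x)$ takes $O(T)$ time and returns an internal node that is a prefix of $x$. It is at least as deep as every prefix of $x$ in a table $C_i$ with $i\le j+1$. If $j\ge h-1$, it equals $\operatorname{top}(x)$.

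When $j$ is smaller, we cannot assign $x$ yet. However, $x$ then has a new path, which identifies it for as long as $C_{j+1}$ exists. When that table is merged with all later ones, the guess becomes exact.

*Proof of Lemma 3(2).* With each stored path $\rho$, keep a small set $V_\rho$, empty for the empty path. When $\rho$ is stored on behalf of a key $x$, let $V_\rho$ be a copy of the set of its longest proper prefix, with $x$ inserted. It has at most $2L$ keys. Each table in the stack also has an associated list of *waiting* keys.

**Invariants.** Between operations, every key is waiting or assigned, and:

- (I1) If $x$ waits at $C_i$, then $\rho=\pi_A(x)[1:i]$ is stored and $x\in V_\rho$.
- (I2) If $x$ is assigned to a node whose parent is in $C_i$, then $\pi_A(x)[1:i-1]$ is stored.

**Lookup.** Compute $j$ and $u=\mathtt{guess}(x)$. Look for $x$ in the set $V_{\pi_A(x)[1:j]}$, which one predecessor search retrieves, and call $\mathtt{search}(x,u)$. This takes $O(T)$ time.

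A waiting key is found by (I1), because the sets $V_\rho$ grow along a path. For an assigned key, (I2) gives $j\ge i-1$. By Observation 3, $u$ is at least as deep as the parent of its node, so Observation 2 applies.

**Insertion.** Probe $\rho=\pi_A(x)$. If $j<h$, add $\rho[1:j+1]$ and let $x$ wait at $C_{j+1}$. Otherwise set $Y=\{x\}$, and repeat the following while $Y$ is nonempty. At the start of each iteration, $\pi_A(y)[1:h-1]$ is stored for every $y\in Y$.

1. For each $y\in Y$, add $\pi_A(y)$ and compute $u_y=\mathtt{guess}(y)$. By Observation 3, this is the current $\operatorname{top}(y)$.
2. Sort $Y$, and assign its keys in increasing order, promoting each leaf whose load reaches $M$.
3. Let $X$ be the set of nodes just promoted. If it is empty, stop.
4. While the stack is nonempty and its last table has at most $2|X|$ nodes, remove that table and put its nodes into $X$. Append a table for $X$, and compute the descriptor of the new stack.
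5. Replace $Y$ by the keys that were waiting at the removed tables.

In Step 2, promotions may make $\operatorname{top}(y)$ deeper than $u_y$. Let $y'$ be the previous key in sorted order, and let $u'$ be $\operatorname{top}(y')$ after its assignment and any resulting promotion. A newly promoted prefix of $y$ is a prefix of an earlier key of $Y$, and so also of $y'$. Thus $\operatorname{top}(y)$ is the deeper of $u_y$ and the ancestor of $u'$ at depth
$$\min\{\operatorname{depth}(u'),\ \operatorname{lcp}(y,y')\},$$
and is found in $O(1)$ time.

**Maintaining the invariants.** Step 1 establishes (I2) for the keys of $Y$ if we stop at Step 3. Otherwise, let the new table have index $h'\le h+1$. The tables before it form a prefix of the old stack.

For a key just assigned, the parent of its node is in a table of index at most $h'$, so Step 1 again gives (I2). For a key assigned earlier, that index either is unchanged or decreases to $h'$, so (I2) is preserved. Keys waiting at the surviving tables keep (I1). A key that waited at a removed table $C_i$ has $i\ge h'$. The first $h'-1$ symbols of its path are therefore unchanged and stored, as the next iteration requires.

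**Time and space.** Each key waits at most once and belongs to $Y$ at most once, so the loop terminates. A key costs $O(T)$ time and $O(1)$ words in the router and the trie. For sorting we use Han's algorithm [Han04], which sorts $m$ words deterministically in $O(m\log\log m)$ time and linear space. This adds $O(\log L)$ time per key.

By Step 4, each table has more than twice as many nodes as the next, so $h\le L$. When a table is removed, its nodes enter a table at least $3/2$ times as large. Each internal node therefore takes part in $O(L)$ constructions, at a total cost of $O(L^{13})$ by Lemma 10. A descriptor costs $O(L^{11})$ and is computed only after a promotion.

Thus each promoted node accounts for $O(M)$ time and space, which we charge to its $M$ keys. The root is charged to the initialization and the first promotion. The amortized time is $O(T+\log L)$, and the space is $O(N)$. ∎

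## 6 Conclusion and open problems

We have shown that a deterministic dictionary in linear space needs only $(\log\log n)^{O(1)}$ worst-case time per operation on the Word-RAM, whatever the word length. As a function of $n$, deterministic membership is therefore exponentially easier than predecessor search, which requires $\Omega(\sqrt{\log n/\log\log n})$ time [BF02]. We have not optimized the powers of $L$, which affect only constant factors in the final bounds.

**The exact complexity.** Our bounds do not meet the $\Omega(\log\log\log n)$ lower bound of [YZ26]. Any faster predecessor structure for keys of $\operatorname{polylog}(n)$ bits improves both theorems for every word length, down to the additive $\log\log n$ that comes from sorting in Theorem 1.

**Worst-case updates.** In Section 5.3, one merge can release many waiting keys, and each of them needs a predecessor search. We do not know whether this work can be spread out so that the bound of Theorem 1 holds in the worst case.
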